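# The Mullins–Sekerka law for a continuum infinite particle system with attraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** An infinite system of point particles that jump in $\mathbb R^3$ is studied. The particles attract each other through the multi-body potential of Widom and Rowlinson, at a fixed low temperature at which a liquid and a vapour coexist. The ranges of the interaction and of the jumps are finite and fixed. We prove that, on the space scale $N$ and the time scale $N^3$, a well prepared liquid droplet moves by the Mullins–Sekerka flow as long as this flow is smooth. For all times, and for general initial states with free energy of surface order, the limits are varifold solutions of the flow. In particular, a spherical droplet evaporates by the Lifshitz–Slyozov law $R(t)^3=R(0)^3-\mathrm{const}\cdot t$. The constant is determined by the jump kernel, the equilibrium densities and the surface tension.

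## 1. Introduction

The stochastic dynamics of an infinite continuum particle system is of special interest when the system has several equilibrium states. Kozitsky and Röckner [20] constructed a Markov process for such a system, a jump version of the Widom–Rowlinson model. They were motivated by the expectation that the phase transition strongly affects the motion. Physics predicts precisely how it does so. If the particles are conserved, a phase boundary of linear size $N$ should move on the time scale $N^3$ by the law of Mullins and Sekerka [24]. That is, the chemical potential is harmonic in each phase, its boundary value is proportional to the mean curvature, and the jump of its normal derivative drives the boundary. This law underlies the theory of coarsening of Lifshitz and Slyozov [22]. In the present work we derive it from the particle dynamics.

We consider the single-component form of the model, in which the attraction is explicit. Let $X=\mathbb R^3$, and let $\Gamma$ be the space of locally finite configurations $\gamma\subset X$. For an activity $z>0$, set
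$$U(\gamma)=\bigcup_{x\in\gamma}B_1(x),\qquad r(x,\gamma)=z\exp\big(-z|B_1(x)\setminus U(\gamma)|\big).\tag{1.1}$$
The Kolmogorov operator is
$$(LF)(\gamma)=\sum_{x\in\gamma}\int_X\frac{a(x-y)}{r(x,\gamma\setminus x)}\,\big[F(\gamma\setminus x\cup y)-F(\gamma)\big]\,dy.\tag{1.2}$$
Thus a particle leaves its position at a rate that decreases with its binding energy. For large $z$ there are two equilibrium phases, a vapour $\nu_0$ and a liquid $\nu_1$. We start from the vapour conditioned to contain a droplet of size $N$. No parameter of (1.2) depends on $N$.

The difficulty is that the chemical potential is of order $1/N$. Local equilibrium must therefore be established with an error $o(1/N)$ per unit volume, in the presence of a fluctuating interface and without a useful spectral gap. Our starting point is that continuum configurations can be displaced along vector fields, so that the system has a stress tensor. The proof has the following steps.

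- (a) In a large box with an arbitrary boundary condition, the excess stress is that of a surface of tension $\tau$. We prove this by deforming the metric in which the interaction is measured.
- (b) Small droplets can be erased at almost no cost in the Dirichlet form. Together with an exchange between two copies of the system, this gives the linear response of the stress to the chemical potential.
- (c) We balance the forces in a thin random neighbourhood of the interface and obtain the Gibbs–Thomson law. A cutoff by the Newton potential of the interface replaces a priori regularity.
- (d) The resulting varifold solutions coincide with the classical one, although they are not known to be rectifiable.

Sect. 2 contains the equilibrium notions, and Sect. 3 contains the result and comments on earlier work. The surface tension is constructed in Sect. 4. Steps (a)–(d) occupy Sects. 5–8, and Sect. 9 completes the proof.

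## Notations

**Sets and spaces.** $B_R(x)$ is the closed ball, $Q_R(x)=x+[-R,R]^3$, and $|\cdot|$ is volume or cardinality. The *hull* of a compact set is its union with its *holes*, the bounded components of its complement. We write $\dot H^1=\{w\in L^6(X):\nabla w\in L^2\}$. A *varifold* is a finite measure $V(dx,dn)$ on $X\times\mathbb S^2$, and $|V|$ is its mass.

**Functions, measures, operators.** We write $\mu(F)=\int F\,d\mu$, $\nu=\nu_0$ and $\mathcal H(f)=\nu(f\log f)$. The Poisson measure of intensity $z$ is $\pi_z$. Constants $C_0$ are absolute, whereas $c,C$ may depend on $z$, $a$ and other fixed data. The activity exceeds a large absolute constant.

## 2. Preliminaries

### 2.1. Gibbs states

A Gibbs state is a probability measure $\mu$ on $\Gamma$ such that
$$\mu\Big(\sum_{x\in\gamma}G(x,\gamma\setminus x)\Big)=\int\mu\big(r(x,\gamma)G(x,\gamma)\big)\,dx.\tag{2.1}$$
Its conditional law in a bounded set $\Lambda$, given the configuration outside, is denoted by $\nu_\Lambda$. The function $r$ is uniformly Lipschitz in $x$ and lies between two positive constants. Hence $\nu_\Lambda$ is stochastically dominated by $\pi_z$ and has density at most $C_\Lambda$ with respect to it.

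Given $\gamma$, let $\bar\gamma$ be Poisson of intensity $z$ on $U(\gamma)^c$. The particles of $\gamma$ have *type* 1 and those of $\bar\gamma$ have type 0. The pair $\eta=(\gamma,\bar\gamma)$ is Gibbs for the two-component model. That is, its conditional laws are $\pi_z\otimes\pi_z$, conditioned on different types being more than 1 apart. We use the same symbol for the laws of $\gamma$ and $\eta$.

A *chain* is a sequence of particles with steps of length at most 1. It has a single type. A *flip* exchanges the types, and the *grey configuration* is $\gamma\cup\bar\gamma$.

The limit $\nu_0$ of the states with empty boundary condition exists and is Euclidean invariant, see [5]. Its flip is $\nu_1$. Their densities are $\rho_i=\nu_i(r(0,\cdot))$, and we set $\rho=\rho_1-\rho_0$.

A *wired system* in a bounded domain $O$ is a law proportional to $2^{\#(\omega)}\pi_z(d\omega)$. Here $\#(\omega)$ counts the components, not containing $\infty$, of a graph on $\omega\cup\xi\cup\{\infty\}$, where $\xi\subset O^c$ is finite. Points within distance 1 are joined. There may be further edges in $\xi\cup\{\infty\}$, and the points in a prescribed set are joined to $\infty$. Summing over the types shows that the grey configuration is a wired system whenever only one type is imposed.

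### 2.2. Clusters and contours

Divide $X$ into closed cubic *cells* $\Delta$ of side $\delta=10^{-4}$, and put $\beta=z\delta^3$. A cell is *void* if it contains no particle of either type. Filling a cell lowers $\#$ by at most $C_0$. Hence, in a wired system and under $\nu_0,\nu_1$,
$$P(m\text{ given cells are void}\mid\text{the grey configuration elsewhere})\le(C_0e^{-\beta})^m.\tag{2.2}$$

Set $\Delta^+=\Delta+Q_4(0)$. A *cluster* is a component of the union of the sets $\Delta^+$ over void cells. Its *size* is the number of these cells. There are at most $C_0^m$ possible clusters of size $m$ whose hull contains a given point.

A vertex of the grid is *mixed* if some, but not all, of its eight cells contain particles of $\gamma$. A *contour* is a component of the union of the cubes $Q_4(v)$ over mixed vertices. A mixed vertex belongs to a void cell. Thus each contour lies in a cluster, and (2.2) holds for mixed vertices with $\beta/8$ in place of $\beta$. In particular, $\rho>0$.

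Each component of the complement of a compact connected subset of $X$ has a connected boundary. For a cluster, all cells within distance 3 of such a boundary are therefore occupied by one type. For a contour, they either all contain particles of $\gamma$ (type 1) or none does (type 0).

For a contour $\mathsf C$, let $j_{\mathsf C}$ be the indicator of those holes whose type differs from that of the outer boundary. Given a family of contours, its *phase function* is $\sum j_{\mathsf C}$ modulo 2 off these contours, and 0 on them. Let $\sigma_R$ be the phase function of the contours of diameter at least $R$. It is the type seen after all shorter contours have been erased, so it is locally determined. A chain cannot cross a boundary of the opposite type. Hence:

**(2.3)** If a particle lies off the contours of diameter at least $R$, and its type differs from $\sigma_R$ there, then all chains through it have diameter less than $R$.

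For $t(\mathsf C)\ge0$, expanding a product and using (2.2) and the entropy inequality gives
$$\nu\Big(f\sum_{\mathsf C\text{ present}}t(\mathsf C)\Big)\le\mathcal H(f)+\sum_{\mathsf C}(C_0e^{-\beta/8})^{m(\mathsf C)}\big(e^{t(\mathsf C)}-1\big).\tag{2.4}$$
Here $f$ is a probability density and $m(\mathsf C)$ is the number of mixed vertices of $\mathsf C$.

### 2.3. Two copies

For a pair $(\eta,\eta')$, call a cell void if it is void in either copy. Let $Y$ be the set of these cells, and form clusters as before. For a cube $\Lambda$, let $D(\Lambda)$ be the cluster containing $\Lambda$ after all cells within distance 2 of $\Lambda$ have been declared void. Its size $m(\Lambda)$ increases with $\Lambda$ and $Y$, and does not depend on the content of these cells.

The *swap* in $D=D(\Lambda)$ exchanges the contents of $D$ between the copies. They are flipped if necessary to match the outer types, and then each hole is flipped if necessary to match its new boundary. The swap is an involution. It preserves $Y$ and the product of the conditional Gibbs laws in any larger box. It exchanges the values $F(\eta)$ and $F(\eta')$ of any flip-invariant function depending on $\Lambda$.

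A *pure system of type* $i$ is either $\nu_i$, or $\nu_\Lambda$ for a finite union of cells $\Lambda$ such that the outside cells within distance 3 are all occupied ($i=1$) or all empty ($i=0$). Its grey configuration satisfies (2.2).

**Lemma 2.1.** *(i) If two pure systems of the same type have the same domain and boundary condition in $Q_{2R}(y)$, their laws in $Q_R(y)$ differ by at most $Ce^{-cR}$ in total variation. In pure systems, covariances of local functions decay exponentially, uniformly in the system.*

*(ii) Let $F(\eta)$ be bounded, flip-invariant and depend on $Q_R(y)$. Conditioning $\nu$ on the set of void cells outside $Q_{R+R'}(y)$ changes its mean by at most $C_R\|F\|_\infty e^{-cR'}$.*

*Proof.* (i) Take independent samples, extended by their type outside their domains. Form the union of $Q_R(y)$ and the contours of both samples, and take the outermost component whose hull contains $y$. Its outer boundary has the common type in both samples. Exchanging the contents of the hull thus preserves the joint weight. By (2.2), the hull stays in $Q_{2R-3}(y)$ except with probability $Ce^{-cR}$. The same exchange, applied to $\frac12(F-F')(G-G')$, bounds covariances.

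(ii) Swap with an independent copy in $D(Q_R(y))$, and use (2.2). ∎

### 2.4. The stress tensor

Let $n$ be the outer normal of $\partial U(\gamma)$. Define the matrix-valued measure
$$T=I\,\big(\gamma+z\mathbb 1_{U^c}\,dx\big)+z\int_{\partial U}\int_0^1 n\otimes n\;\delta_{y-sn}\,ds\,dS(y).\tag{2.5}$$
The area of $\partial U$ in a unit cube is at most $C_0$. Indeed, points of $\partial U$ with normal close to a direction $e$ are at least $1/2$ apart on each line parallel to $e$.

We have $\nabla_x\log r(x,\gamma\setminus x)=-z\int n\,dS$, the integral being over the part of $\partial B_1(x)$ that lies in $\partial U$. Write $b(y-n)=b(y)-\int_0^1(n\cdot\nabla)b(y-sn)\,ds$ and apply the divergence theorem. For smooth compactly supported $b$ this gives
$$\sum_{x\in\gamma}\frac{\operatorname{div}_x(rb)}{r}(x,\gamma\setminus x)=\int\nabla b:dT.\tag{2.6}$$

By the two-component version of (2.1), the mean of the last term in (2.5) is an integral over pairs with $|x-y|=1$. Its integrand involves the probability that $x\notin U(\bar\gamma)$ and $y\notin U(\gamma)$. So the mean is unchanged if $\gamma$ is replaced by $\bar\gamma$ in that term. Likewise, $\gamma$ has the same mean as $z\mathbb 1_{U(\bar\gamma)^c}dx$. Both statements hold in the interior of any box, for any boundary condition. By Euclidean invariance, $\nu_0(T)=\nu_1(T)=pI\,dx$ for some $p$.

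Fix a smooth radial mollifier $k$ of small support, and put $T_y=k*T(y)$. A local function is called *null* if, in some cube, its conditional mean vanishes for every boundary condition. Symmetrizing the surface term and replacing $\gamma$ as above, we obtain a bounded, local, flip-invariant $F_y(\eta)$ such that
$$T_y-F_y\ \text{ is null}.\tag{2.7}$$

## 3. The Statement

### 3.1. The process

The kernel $a\ge0$ is bounded, radial and compactly supported, and it is bounded away from zero near the origin. Set $\kappa=\frac16\int|x|^2a(x)\,dx$. By (2.1), the operator $L$ is symmetric in $L^2(\nu)$, with the form
$$\mathcal E(g)=\frac12\,\nu\iint a(x-y)\,[g(\gamma\cup x)-g(\gamma\cup y)]^2\,dx\,dy.$$
By [19, Theorems 3.1 and 3.2], the closure of this form from cylinder functions is associated with a conservative, $\nu$-reversible Hunt process $\gamma_t$ that solves the martingale problem for $L$. The hypotheses hold because $r$ is bounded above and below. For $h\in C_c^\infty(X)$, put
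$$\langle\varrho^N_t,h\rangle=N^{-3}\sum_{x\in\gamma_{N^3t}}h(x/N).$$
We consider initial laws $f^N_0\nu$ such that
$$f_0^N\le e^{N^2(\mathfrak F+o(1))},\qquad \langle\varrho^N_0,h\rangle\to\int(\rho_0+\rho\chi_0)h\quad\text{in probability},\tag{3.1}$$
where $\mathfrak F<\infty$ and $\chi_0$ is the indicator of a set of finite volume.

### 3.2. Formulating the result

The surface tension $\tau>0$ is defined in Lemma 4.2.

**Definition 3.1.** A smooth family of bounded open sets $\Omega_t$ is a *classical solution* if its outward normal velocity is
$$v=\frac\kappa\rho\,(\partial_nw^{\rm out}-\partial_nw^{\rm in}).$$
Here $w\in\dot H^1$ is harmonic off $\partial\Omega_t$, and $\rho w=\tau\mathsf H$ on $\partial\Omega_t$, where $\mathsf H$ is the sum of the principal curvatures.

**Definition 3.2.** A weakly continuous family of indicators $\chi_t$ of sets of finite volume is a *varifold solution* with datum $(\chi_0,\mathfrak F)$ if there are $w\in L^2(\mathbb R_+;\dot H^1)$, varifolds $V_t$ and $c_0\in(0,1]$ with the following properties. First,
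$$\rho\,\partial_t\chi=\kappa\Delta w\tag{3.2}$$
in distributions. Second, for a.e. $t$ and all $B\in C_c^\infty(X;X)$,
$$\int_{\mathbb S^2}n\,V_t(\cdot,dn)=-\nabla\chi_t,\qquad \tau\int(I-n\otimes n):\nabla B\,dV_t=\rho\int\chi_t\operatorname{div}(w_tB),\tag{3.3}$$
$$\tau\operatorname{Per}\chi_t+c_0\tau\,(|V_t|-\operatorname{Per}\chi_t)+\kappa\int_0^t\|\nabla w_s\|_2^2\,ds\le\mathfrak F.\tag{3.4}$$

**Theorem 3.3.** *There is $z_0$ such that the following holds for every $z\ge z_0$ and all initial laws satisfying (3.1).*

*(i) Every subsequence has a further subsequence along which the finite-dimensional distributions of $\varrho^N$ converge. Almost every limiting path is $\rho_0+\rho\chi_t$, where $\chi$ is a varifold solution with datum $(\chi_0,\mathfrak F)$.*

*(ii) For every bounded smooth $\Omega_0$ there are initial laws with $\chi_0=\mathbb 1_{\Omega_0}$ and $\mathfrak F=\tau\operatorname{Per}\Omega_0$. For any such laws, if $\Omega_t$ is a classical solution on $[0,t_0]$, then for all $t\le t_0$ and $h\in C^\infty_c(X)$,*
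$$\langle\varrho_t^N,h\rangle\to\rho_0\int_Xh+\rho\int_{\Omega_t}h\quad\text{in probability}.$$

*(iii) If in addition $\Omega_0$ is a ball of radius $R_0$, this convergence holds for all $t\ge0$, with $\Omega_t$ the concentric ball of radius*
$$R(t)=\Big(R_0^3-\frac{6\kappa\tau}{\rho^2}\,t\Big)_+^{1/3}.$$

### 3.3. Comments

The model is due to Widom and Rowlinson [29]. Its phase transition was proved by Ruelle [25], and the representation by wired systems is that of [5].

The problem of deriving curvature flows from stochastic dynamics is discussed by Spohn [27]. The published derivations known to us use a diverging interaction range [8, 17], fast stirring [12], zero temperature [21], or an effective interface model [11]. For conservative dynamics with Kac interactions, Giacomin and Lebowitz [13] obtained the Mullins–Sekerka law by formal asymptotics. For the Cahn–Hilliard equation the limit was proved in [1, 6], and Definition 3.2 is modelled on the solutions of Chen [6]. In Theorem 3.3 there is no intermediate mean-field equation.

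Several ideas come from earlier work.

- Formula (2.5) is the Irving–Kirkwood stress [15], and Proposition 5.4 is a form of the Kirkwood–Buff formula [18].
- The use of entropy and the Dirichlet form follows [14].
- Exchanges between copies go back to [28], and the congestion bound in Lemma 6.2 is in the spirit of [16].
- The covering by flat cylinders comes from the Wulff construction [2, 4]. Lemma 5.1 imitates the density estimates of [3].
- Fischer, Hensel, Laux and Simon [10] proved weak–strong uniqueness for integer rectifiable solutions in bounded domains. Their theorem does not cover Definition 3.2. In Sect. 8 we use their relative energy and their separation of times of large dissipation. We replace their graph reduction by a penalization as in [7], combined with monotonicity as in [26].

In (1.2) the rate depends on the point of departure, whereas in [20] it depends on the target. Both forms belong to the class considered in [19]. Our choice makes the current a gradient, which gives (3.2). We do not treat the non-gradient rates of [20], nor temperatures close to the critical one.

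## 4. The Surface Tension

Let $Z_h$ be a right cylinder with axis $e$, height coordinate $x\cdot e\in[-h,h]$, and a square base of side $L$. Let $\mathrm{Sep}_h$ be the event that no chain in $Z_{h+2}$ joins $\{x\cdot e>h\}$ to $\{x\cdot e<-h\}$.

We also need deformed models. Let $A$ be a matrix with $|A|\le1$. Let $\theta\in C_c^\infty$ take values in $[0,1]$, with first and second derivatives bounded by 1. For small $|s|$, the *model $s$* has activity $z_s(x)=z\det(I-s\theta(x)A)$. Particles of different types at $x,y$ exclude each other if
$$|(I-s\bar\theta(x,y)A)(y-x)|\le1,$$
where $\bar\theta$ is the mean of $\theta$ on the segment $[x,y]$. This model is flip-symmetric. Subsects. 2.1–2.3 apply to it with $\beta/2$ in place of $\beta$. Its vapour state is $\nu^s$.

Consider wired systems in $O=Z_{h+h'}$, where $\log^2L\le h'$ and $h+h'\le L$. An *exterior datum* $\mathsf e$ consists of $\xi$ and the edges in $\xi\cup\{\infty\}$. An *interior datum* $\mathsf i$ consists of a deformation and an event, both supported in $Z_{h+2}$. Let $\mathcal Z(\mathsf e,\mathsf i)$ be the total weight of that event.

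**Lemma 4.1.** *For large $L$,*
$$\mathcal Z(\mathsf e,\mathsf i)\,\mathcal Z(\mathsf e',\mathsf i')\le e^{C(h+h')L}\,\mathcal Z(\mathsf e,\mathsf i')\,\mathcal Z(\mathsf e',\mathsf i).$$

*Proof.* Sample independently from the two normalized weights on the left. Take the union of the cells meeting $Z_{h+20}$ and of the sets $\Delta^+$, over void cells $\Delta\subset O\setminus Z_{h+4}$. Let $D$ be the hull of the component containing $Z_{h+20}$. By (2.2), with probability at least $1/2$ the set $D$ stays at distance 20 from the two ends of $O$. On this event exchange the contents of $D$. This does not change $D$, so the map is injective.

At points of $\partial D\cap O$ farther than 10 from the lateral face, all nearby cells are occupied in both samples. Moreover, $\partial D$ is connected and meets the lateral face. Hence every graph component with a vertex within distance 2 of $\partial(D\cap O)$ comes within bounded distance of that face. There are at most $C(h+h')L$ such components, before and after the exchange. Every other component is determined either by the inner data alone or by the outer data alone. ∎

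**Lemma 4.2.** *There is $\tau\in(0,\infty)$ with the following property. If $h=\varepsilon L$ with $\varepsilon$ small and $L$ large, every wired system in $Z_{2h}$ given by an exterior datum satisfies*
$$|\log P(\mathrm{Sep}_h)+\tau L^2|\le C\varepsilon L^2.$$
*If the base is instead a parallelogram of area $S$ close to that square, then $\log P(\mathrm{Sep}_h)\le-\tau S+C\sqrt\varepsilon L^2$. The same bounds hold for $\nu$, given the grey configuration outside $Z_{2h}$.*

*Proof.* Put $\phi_h(L)=\log\nu(\mathrm{Sep}_h)$. It does not depend on the position of the cylinder. By Lemma 4.1, any exterior datum changes it by $O((h+\log^2L)L)$.

Cut a base of side $jL$ into $j^2$ squares. Separation in the large cylinder implies separation in all the small ones. The converse holds after the particles near their lateral faces are deleted, and deletion costs a factor at most $2e^\beta$ per cell. Successive conditioning gives
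$$\phi_h(jL)=j^2\big[\phi_h(L)+O((h+\log^2L)L)\big].$$
As $\phi_h$ is monotone, $\tau_h=-\lim L^{-2}\phi_h(L)$ exists, and $|\phi_h(L)+\tau_hL^2|\le C(h+\log^2L)L$. The numbers $\tau_h$ decrease to some $\tau$, which proves the first bound. The second follows by inscribing squares of side $\sqrt\varepsilon L$.

Finally, take $e$ along the grid. On $\mathrm{Sep}_h$, planar duality gives a left-to-right crossing of void cells in each vertical slice of cells. So (2.2) yields $\tau>0$. ∎

From now on we write $\sigma^N=\sigma_{\log^2N}$.

**Lemma 4.3.** *For bounded smooth $\Omega$ there are events $\mathcal A_N\subset\Gamma$ with $\nu(\mathcal A_N)\ge e^{-N^2(\tau\operatorname{Per}\Omega+o(1))}$ on which $\sigma^N(N\cdot)\to\mathbb 1_\Omega$ in $L^1_{\rm loc}$.*

*Proof.* Cover $\partial(N\Omega)$, up to area $\varepsilon N^2$, by disjoint cylinders $Z_{2h}$ with $h=\varepsilon L$, in which the surface has height less than $h/2$. Each $L$ is a small fixed multiple of $N$. Require separation in each cylinder. Require also the absence of particles near the lateral faces and near the uncovered part of the surface. By Lemma 4.2 this has probability at least $e^{-N^2(\tau\operatorname{Per}\Omega+C\varepsilon)}$. No chain then crosses the $\varepsilon N$-neighbourhood of the surface.

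By (2.2), with conditional probability tending to one, the void cells outside that neighbourhood form no cluster through any point $x$ with diameter exceeding $\log^{3/2}(N+|x|)$. Each component of the complement of the neighbourhood then has a unique giant graph component. Given the grey configuration, the types of bounded graph components are independent and uniform. So the giants have the desired types with probability bounded below. In that case $\sigma^N(N\cdot)$ is within $C\varepsilon$ of $\mathbb 1_\Omega$ in $L^1(B_{1/\varepsilon})$. Let $\varepsilon\to0$ slowly. ∎

## 5. Interfaces in a Box

Let $\Lambda=\Lambda_x$ be the union of the cells in $Q_{\ell/2-10}(x)$. A contour is *long* if its diameter is at least $\sqrt\ell$. Let $\Sigma$ be the union of the long contours, and let $\sigma=\sigma_{\sqrt\ell}$. All statements about $\nu_\Lambda$ are uniform in the boundary condition. An event is *negligible* if its probability is at most $e^{-\ell^{1/3}}$.

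### 5.1. Density estimates

**Lemma 5.1.** *Off a negligible event, the following holds whenever $R\ge\ell^{2/3}$ and $Q_{3R}(y)\subset\Lambda$. We have $|\Sigma\cap Q_R(y)|\le CR^2$. If $y\in\Sigma$, then each value of $\sigma$ fills at least a fraction $c$ of $Q_R(y)$, and $|\Sigma\cap Q_R(y)|\ge cR^2$.*

*Proof.* Let $Q\subset Q_{2R}(y)$ be a cube of cells. Let $Q'$ and $Q''$ be obtained by moving its faces inward by $2\sqrt\ell$ and $4\sqrt\ell$. Fix a type $i$. Let $J$ be the set of cells within distance 1 of $\partial Q$ that lie in $\Sigma\cup\{\sigma\ne i\}$.

For a fixed value of $J$, delete the particles in $J$, at the cost $(2e^\beta)^{|J|}$. By (2.3), every chain outside $Q'$ from the 1-neighbourhood of $Q'$ to $Q^c$ now has type $i$. Given this event and the grey configuration outside $Q'$, the grey configuration in $Q'$ is a wired system.

Long contours meeting $Q''$ have connected pieces in $Q'$ with at least $c\sqrt\ell$ vertices each. By (2.2), such pieces have $m\ge c\sqrt\ell$ or more vertices in total with probability at most $e^{-m}$. Summing over $J$, $Q$ and $i$, we obtain off a negligible event
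$$|\Sigma\cap Q''|\le C|J|\log(CR^2/|J|)\le CR^2(|J|/R^2)^{5/6}.\tag{5.1}$$
This gives the upper bound.

Let $v_jR^3$ be the volume of $\Sigma\cup\{\sigma\ne i\}$ in $Q_{R(1+2^{-j})/2}(y)$. Between two consecutive cubes choose $Q$ with $|J|\le C2^jv_jR^2$. If $v_0$ is small, (5.1) and the relative isoperimetric inequality give $v_{j+1}\le C(2^jv_j)^{5/4}$. Then $v_jR^3$ is below the volume of one cell after $O(\log\log\ell)$ steps, so $y\notin\Sigma$. This proves the bound on the fractions. The last bound follows by isoperimetry. ∎

### 5.2. Freezing the interface

Let $\Sigma^*$ be the union of $\overline{\Lambda^c}$, the long contours, and the contours meeting $\overline{\Lambda^c}$. Call a cell *frozen* if it has a vertex within sup-distance 4 of $\Sigma^*$. The *frozen data* are $\Sigma^*$ and the particles of $\gamma$ in frozen cells.

In each component of $X\setminus\Sigma^*$ the frozen cells have one type, since a short contour cannot enclose a component of $\Sigma^*$. Given the frozen data, the remaining configuration thus consists of independent pure systems, conditioned to have no long contour. This conditioning removes a negligible event. We write $E^\circ$ for the expectation without it.

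Let $\Phi_y$ depend on $\gamma\cap Q_R(y)$, with $R$ fixed and $|\Phi_y|\le C(1+\gamma(Q_R(y)))$. Let $\Xi_x$ be the norm of the average of $\Phi_y-\nu_{\sigma(y)}(\Phi_y)$ over $y\in Q_{\ell^{2/3}}(x)$.

**Lemma 5.2.** *As $\ell\to\infty$, we have $\nu_{\Lambda_x}(\Xi_x^2)\to0$ and $\nu_{\Lambda_x}(e^{\Xi_x})\to1$.*

*Proof.* By Lemma 5.1, only a vanishing fraction of the averaging cube is within any fixed distance of $\Sigma^*$. Apply Lemma 2.1(i) to the mean and variance under $E^\circ$. Poisson domination gives uniform integrability. ∎

**Corollary 5.3.** *Let $f\le e^{CN^2}$, and let $\mathcal W$ be a fixed ball dilated by $N$. Under $f\nu$, the means of $N^{-3}\int_{\mathcal W}\Xi_x\,dx$ and $N^{-3}\int_{\mathcal W}|\sigma-\sigma^N|$ vanish as $N\to\infty$ and then $\ell\to\infty$. The mean perimeter of $\sigma^N$ in $\mathcal W$ is at most $CN^2$ for large $N$, with $C$ independent of the ball. Moreover,*
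$$N^{-3}\sum_{x\in\gamma}h(x/N)-\int\big(\rho_0+\rho\,\sigma^N(Nx)\big)h(x)\,dx\to0\quad\text{in mean}.$$

*Proof.* For $\Xi$, use successive conditioning in disjoint boxes and the entropy inequality, and then average over translations of the boxes. The functions $\sigma$ and $\sigma^N$ differ only in hulls of contours with diameter in $[\sqrt\ell,\log^2N)$. Apply (2.4) to those whose hulls meet $\mathcal W$, with $t$ equal to the volume of the hull divided by $\log^6N$. For the perimeter, take $t=m$ on the longer contours meeting $\mathcal W$. The last claim follows with $\Phi_y=\gamma(Q_1(y))/8$. ∎

### 5.3. The Kirkwood–Buff formula

Let $\varphi$ be smooth and supported in $(-\frac12,\frac12)^3$, with $0\le\varphi\le1$. Put
$$\varphi_x(y)=\varphi\Big(\frac{y-x}\ell\Big),\qquad S_x=\int\varphi_x(y)\,(T_y-pI)\,dy.$$
Let $\mathcal K$ be the closed convex cone of pairs $\big(\int(I-n\otimes n)\,dm,\int n\,dm\big)$, where $m$ is a finite measure on $\mathbb S^2$.

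**Proposition 5.4.** *Fix $\varphi$ and $\varepsilon>0$. For large $\ell$ there is a function $\alpha_x\ge0$ of the grey configuration in $\Lambda$ such that*
$$\nu\big(e^{(1-\varepsilon)\tau\alpha_x}\,\big|\,\text{the grey configuration outside }\Lambda\big)\le2.\tag{5.2}$$
*Put $\hat\alpha_x=\min(\alpha_x,C_0|\Sigma\cap\Lambda|)$ and $\mathsf{err}=\varepsilon\,\nu_\Lambda(|\Sigma\cap\Lambda|)+\ell^{-6}$. Then*
$$-\operatorname{tr}\nu_\Lambda(S_x)\le2\tau\,\nu_\Lambda(\hat\alpha_x)+\mathsf{err},\qquad \operatorname{dist}\Big(\nu_\Lambda\Big(-S_x,\ \tau\int\varphi_x\nabla\sigma'\Big),\ \mathcal K\Big)\le\mathsf{err}.\tag{5.3}$$
*Here $\sigma'$ is any random $\{0,1\}$-valued function that is constant on cells and on the components of $\Lambda\setminus\Sigma$.*

*Proof.* Put $\Theta=E^\circ T-pI\,dx$. By Lemma 2.1(i),
$$|\Theta|(\Delta)\le Ce^{-c\operatorname{dist}(\Delta,\Sigma^*)}+C\gamma(\Delta)\mathbb 1_{\{\Delta\text{ frozen}\}}.\tag{5.4}$$
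Below, $\mathcal A$ is an event determined by the frozen data, with $\nu_\Lambda(\mathcal A)\ge\ell^{-30}$, on which the conclusions of Lemma 5.1 hold. Events of smaller probability contribute $O(\ell^{-12})$ to the means in (5.3).

*Step 1: sums along the interface.* Let $X_\Delta\ge0$ be the translates of a local function bounded by $C(1+\gamma(\Delta))$. Suppose it depends on a parameter and tends to zero pointwise. For any fixed $\lambda$, Hölder's inequality and successive conditioning eventually give
$$\nu_\Lambda\Big(\exp\lambda\sum_{\Delta\in J}X_\Delta\Big)\le2^{|J|}$$
for every fixed set $J$ of interior cells.

In an interior cube of side $L\asymp\ell$, the set $\Sigma$ has at most $e^{CL^2}$ possible values on $\mathcal A$. Indeed, it is covered by connected pieces with at least $c\sqrt\ell$ vertices each and $O(L^2)$ vertices in total. Take a union bound and apply Jensen's inequality with $\lambda$ large. For each fixed $R$ we get
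$$\nu_\Lambda\Big(\sum X_\Delta\,\Big|\,\mathcal A\Big)=o(1)L^2,\tag{5.5}$$
where the sum is over the cells of that cube within distance $R$ of $\Sigma$.

*Step 2: a flat cylinder.* Consider an interior cylinder with $L\asymp\ell$ and $h=\varepsilon'L$. Suppose that on $\mathcal A$, in the 3-neighbourhood of $Z_{14h}$, the set $\Sigma$ lies at heights below $h/2$ in absolute value. Suppose also that $\sigma=1$ above this layer and $\sigma=0$ below it. Let $\theta$ be supported in $Z_{6h}$ and equal to 1 at distance more than $h$ from its boundary. We claim that
$$\nu_\Lambda\Big(\int\theta\,d\Theta\,\Big|\,\mathcal A\Big)=-\tau(I-e\otimes e)L^2+o(1)L^2\tag{5.6}$$
as $\ell\to\infty$ and then $\varepsilon'\to0$. Let $\mathcal Z_s(\mathcal A)$ be the weight of $\mathcal A$ in $\Lambda$ in the model $s$. Let $\mathsf b_s$ be the logarithm of the ratio of the vapour partition functions of the models $s$ and 0, in the infinite volume limit.

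For an upper bound, delete the particles in a shell of thickness 2 around the lateral face of $Z_{13h}$. This costs $e^{ChL}$. By (2.3), $\mathrm{Sep}_h$ holds. Also, chains in the cylinder that cross the heights $[12h+1,13h-1]$ have type 1, and those crossing the opposite heights have type 0.

Impose these types, and fix the grey configuration outside $O=Z_{12h}$. On $\mathrm{Sep}_h$, particles in $O$ cannot create a new connection between oppositely imposed types. The number of admissible assignments of types is therefore $2^\#$ times a factor depending only on the outside. Apply Lemma 4.1 to the interior data $(s,\mathrm{Sep}_h)$ and $(0,\mathrm{Sep}_h)$, taking the second exterior datum from the vapour. Integrating over both exterior data gives
$$\frac{\mathcal Z_s(\mathcal A)}{\mathcal Z_0(\Gamma)}\le e^{ChL+\mathsf b_s}\,\frac{\nu^s(\mathrm{Sep}_h)}{\nu(\mathrm{Sep}_h)}.$$
Where $\theta=1$, the linear map $I-sA$ transforms the model $s$ into the undeformed one. It multiplies areas orthogonal to $e$ by $1-sA:(I-e\otimes e)+O(s^2)$. Lemma 4.2, applied to a right cylinder inscribed in the image, yields
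$$\log\frac{\mathcal Z_s(\mathcal A)}{\mathcal Z_0(\mathcal A)}\le\mathsf b_s+s\tau A:(I-e\otimes e)L^2+C(s^2+\sqrt{\varepsilon'})L^2.\tag{5.7}$$

For a lower bound, note that the weight of $\gamma$ is $\prod_xz_s(x)\exp\int_{U_s^c}z_s$, where $U_s$ is the region excluded by $\gamma$. Its logarithmic derivative in $s$ is $-T^s(X)$, where
$$T^s=-\partial_s\log z_s\,\big(\gamma+z_s\mathbb 1_{U_s^c}dx\big)+\int_{\partial U_s}z_s(y)\,v_s(y)\int_0^1\delta_{x+t(y-x)}\,dt\,dS(y).$$
Here $v_s$ is the normal velocity of $\partial U_s$, and $x$ is the particle to which $y$ belongs. In particular, $T^0=\theta A:T$. As in subsect. 2.4, the surface term is locally bounded, and $T^s$ has the same mean in the two phases of the model $s$.

Put $\Theta^s=E_s^\circ T^s-\nu^s(T^s)$. Integrating the logarithmic derivative with the frozen data fixed, and using Jensen's inequality, we get
$$\log\frac{\mathcal Z_s(\mathcal A)}{\mathcal Z_0(\mathcal A)}\ge\mathsf b_s-\int_0^s\nu_\Lambda\big(\Theta^{s'}(X)\,\big|\,\mathcal A\big)\,ds'-1.\tag{5.8}$$

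The integrand differs from its value at $s'=0$ by $o(1)L^2$ as $s\to0$, uniformly in $\theta$ and $\varepsilon'$. To see this, first discard the cells farther than $R$ from $\Sigma$. By Lemma 2.1(i) they contribute $O(e^{-cR})L^2$. For each remaining cell, the same lemma reduces the expectations to pure systems in a cube of side $R'$, with error $O(e^{-cR'})$. In that cube the densities of the models $s'$ and 0 differ by $O_{R'}(s)$ in $L^2$.

It remains to control $X_\Delta=\sup|T^{s'}(\Delta)-T^0(\Delta)|$, the supremum being over $|s'|\le|s|$, $A$ and $\theta$. The excluded regions converge to balls in $C^1$, and distinct spheres meet in sets of zero area. Hence $X_\Delta\to0$ for every configuration, and (5.5) applies. Now let $s\to0$, $R'\to\infty$ and $R\to\infty$, in this order.

Combining (5.7) and (5.8) for $s=\pm(\varepsilon')^{1/4}$ proves (5.6).

*Step 3: compactness.* Choose an interior cube containing $\operatorname{supp}\varphi_x$, with a margin proportional to $\ell$. If $\Sigma$ misses this cube, the contributions to (5.3) are exponentially small by (5.4). Otherwise $|\Sigma\cap\Lambda|\ge c\ell^2$, so an error $o(\ell^2)$ suffices.

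Rescale by $\ell$. By Lemma 5.1, the pairs $(\Sigma,\sigma)$ accumulate on a compact set of pairs $(\Sigma_\infty,\chi)$, for local Hausdorff and $L^1$ convergence. The density estimates show that $\Sigma_\infty$ is the essential boundary of $\chi$. By Federer's theorem it agrees with the reduced boundary up to a set of zero area. By De Giorgi's theorem and the density estimates, it is flat in the Hausdorff sense at reduced boundary points; see [23] for both theorems.

Vitali's theorem gives finitely many small disjoint cylinders as in Step 2 that cover the relevant part of $\Sigma_\infty$ up to arbitrarily small area. We can arrange that $\varphi$ and the normal are almost constant in each, on average. The hypotheses of Step 2 persist in a neighbourhood of $(\Sigma_\infty,\chi)$.

Cover the rest of $\Sigma_\infty$, including the parts where $\theta\ne1$, by small cubes. The upper density bound shows that the corresponding part of $\Sigma$ has volume $o(1)\ell^2$. Its contribution to $\Theta$ is $o(1)\ell^2$, by (5.4) and by (5.5) with $X_\Delta=(\gamma(\Delta)-j)_+$, $j\to\infty$. Consequently, on such a neighbourhood,
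$$\nu_\Lambda(S_x\mid\mathcal A)=-\tau\ell^2\int_{\Sigma_\infty}\varphi\,(I-n\otimes n)\,dS+o(1)\ell^2.$$
The rescaled functions $\sigma'$ have bounded perimeter. Each limit has gradient $\vartheta n\,dS$ on $\Sigma_\infty$, with $\vartheta\in\{0,\pm1\}$. The limiting pair in (5.3) thus lies in $\mathcal K$.

Cover the compact set by finitely many such neighbourhoods, and split the probability space into corresponding events $\mathcal A$. Each neighbourhood comes with a family of cylinders. Let $\alpha_x$ be the largest total base area among those families in all of whose cylinders $\mathrm{Sep}_h$ holds, or 0 if there is none. Lemma 4.2 gives (5.2). On each $\mathcal A$, separation holds for the corresponding family, whose area is at most $C_0|\Sigma\cap\Lambda|$. Summing over the events $\mathcal A$ proves (5.3). ∎

## 6. The Cost of Local Changes

Throughout this section, $f=g^2\le e^{CN^2}$ is a probability density with $g\ge0$ in the domain of $\mathcal E$. Put
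$$\mathcal D=N\mathcal E(g),\qquad u_y=g(\gamma\cup y)-g(\gamma),\qquad\bar u=k*u.$$
We write $\mathbb E,\mathbb P$ for the law $f\nu\otimes\nu$ of $(\eta,\eta')$, and $\mathbb E_0$ for $\nu\otimes\nu$.

### 6.1. Adding a particle

Let $[\![u]\!]^2=\iint a(x-y)(u_x-u_y)^2$, so that $\nu([\![u]\!]^2)=2\mathcal D/N$. We may assume $k+|\nabla k|\le Ca$. Then
$$\|u-\bar u\|_2+\|\nabla\bar u\|_2\le C[\![u]\!].\tag{6.1}$$
For cylinder functions, $u$ has compact support. Passing to the closure gives $\bar u\in\dot H^1$ almost surely. For $W\ge0$, the Schur test applied to $W^{1/2}(-\Delta)^{-1}W^{1/2}$ yields
$$\int W(u^2+\bar u^2)\le C\big(\|W\|_\infty+\big\|W*|\cdot|^{-1}\big\|_\infty\big)[\![u]\!]^2.\tag{6.2}$$
In particular, $\nu\int_{\mathcal W}u^2\le CN\mathcal D$.

**Lemma 6.1.** *Suppose $\nu_\Lambda(G)=0$ and $|G|\le1+\gamma(\Lambda)$. There is a kernel $\varkappa$, independent of $f$, with $|\varkappa|\le C_\Lambda$ and*
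$$\nu_\Lambda(fG)=\int_\Lambda\nu_\Lambda\big(\varkappa(y,\gamma)\,[f(\gamma\cup y)-f(\gamma)]\big)\,dy.$$
*The kernel is local if $G$ is local.*

*Proof.* Subtract $f(\gamma\setminus\Lambda)$ from $f$, and add the particles of $\Lambda$ in a uniformly random order. With $j=\gamma(\Lambda)$, this gives
$$\varkappa(y,\gamma)=\sum_{l\ge0}\frac{j!}{(j+l+1)!}\int_{\Lambda^l}G(\gamma\cup y\cup\mathbf x)\,q\,d\mathbf x.$$
Here $q\le z^{l+1}$ is the ratio of the weights of $\gamma\cup y\cup\mathbf x$ and $\gamma$. ∎

Note that $f(\gamma\cup y)-f(\gamma)=2gu_y+u_y^2$. Let $E$ be an event determined by $Y$ outside the 2-neighbourhood of $\Lambda$. Its conditional probability given $\gamma$ does not depend on $\gamma\cap\Lambda$. Lemma 6.1 then shows that, in the $\mathbb E$-mean of a bounded function over $E$, resampling $\Lambda$ according to $\nu_\Lambda$ causes an error at most
$$C_\Lambda\Big(\mathbb P(E)\,\nu\!\int_\Lambda u^2\Big)^{1/2}+C_\Lambda\,\nu\!\int_\Lambda u^2.\tag{6.3}$$
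Linear growth in $\gamma(\Lambda)$ is also allowed.

### 6.2. Erasing a droplet

A *block* of size $m$ is a connected union $D$ of $m$ sets $\Delta^+$. It is *present* if all but $C_0$ of these cells are void, and every void cell whose $\Delta^+$ meets $D$ is among them. Clusters are present blocks. So are the sets $D(\Lambda)$ for cubes $\Lambda$ of a fixed size.

To *erase* a present block in $\eta$, flip the holes whose type differs from the outer type. Then refill $D$ by Poisson particles of the outer type, conditioned to occupy every cell. Let $g^D$ be the value of $g$ after this operation. Expectations include the refill. Sums over $D$ below run over the blocks of size $m$ whose hull contains $y$.

**Lemma 6.2.** *Let $\widetilde W\ge0$ be a function of $Y$, increasing in the cells of $Q_{C_0m}(y)$. Then*
$$\sum_D\mathbb E_0\big[\widetilde W(Y\setminus D)\,(g^D)^2;\ D\text{ present}\big]\le Ce^{-3\beta m/4}\,\mathbb E\widetilde W,\tag{6.4}$$
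$$\sum_D\mathbb E_0\big[\widetilde W(Y\setminus D)\,(g-g^D)^2;\ D\text{ present}\big]\le\int_{Q_{C_0m}(y)}\mathbb E_0\big[\widetilde W\,\Upsilon_y\,u_{y'}^2\big]\,dy'.\tag{6.5}$$
*Here $\Upsilon_y\le Ce^{\beta m/100}$ depends only on the void cells of the two copies in $Q_{C_0m}(y)$. Its $\mathbb E_0$-mean, given the grey configurations outside this cube, is at most $Ce^{-3\beta m/4}$.*

*Proof.* Fix $D$ and the state of each of its cells in $\eta$: void, type 0 or type 1. There are at most $C_0^m$ choices. A void cell has weight 1, and a cell of a prescribed type has weight $e^\beta-1$. Flips preserve weights. So the law of the erased configuration has density at most $(e^\beta-1)^{-m(\eta)}$ with respect to $\nu$, where $m(\eta)$ counts the void cells of $\eta$ in $D$. Using (2.2) for the void cells of $\eta'$ proves (6.4).

For (6.5), choose a direction $e$ such that each slab of width 4 orthogonal to $e$ meets at most $C_0m^{5/6}$ cells of $D$. Such a direction exists. Indeed, for random $e$, the expected number of pairs of cells meeting a common slab is at most $C_0\sum(1+\text{distance})^{-1}\le C_0m^{5/3}$.

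Sweep through $D$ and the holes to be flipped, in the order of $e\cdot$centre, one cell at a time. Empty the cells at the front. Insert their new content at distance $1+\delta\sqrt3$ behind the front. All intermediate configurations are admissible, and there are $O(m^3)$ steps.

Suppose that at some step $m_<$ void cells have been refilled and $m_=$ cells are temporarily empty. The law of the intermediate configuration has density at most
$$(e^\beta-1)^{-m_<}(2e^\beta)^{m_=}\tag{6.6}$$
with respect to $\nu$. A ray in direction $-e$ from a flipped hole must cross $D$ between the two types. It therefore meets void cells along a length at least $1-2\delta\sqrt3$. The temporarily empty cells lie in a slab of width $1+2\delta\sqrt3$. Fubini's theorem and the choice of $e$ give
$$m_=\le\big(1+\tfrac1{400}\big)m_<+C_0m^{5/6}.$$
Thus (6.6) is at most $Ce^{\beta m/200}$.

Apply the Cauchy–Schwarz inequality along the sweep. Removing the particles of a cell one by one gives
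$$\nu\big([g(\gamma)-g(\gamma\setminus\Delta)]^2\big)\le C\int_\Delta\nu(u_{y'}^2)\,dy'.$$
This remains true with a weight that increases when cells become void. The void cells outside $D$ stay void during the sweep, so $\widetilde W(Y\setminus D)$ is bounded by the current value of $\widetilde W$.

Define $\Upsilon_y$ as the sum, over all choices and steps, of $Cm^3$ times (6.6) times an indicator. The indicator requires the following cells to be void, apart from the cell being changed: the temporarily empty cells, the void cells of $\eta$ not yet reached, and the required cells of $\eta'$. This proves (6.5) and the supremum bound.

By (2.2), the conditional mean of the indicator cancels the factor $e^{\beta m_=}$. Together with the first factor in (6.6), it leaves $C_0e^{-\beta}$ for all but $O(m^{5/6})$ of the $m$ cells. This gives the bound on the mean. ∎

From now on $K=\lceil8\beta^{-1}\log N\rceil$.

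**Corollary 6.3.** *Let $\mathcal G_y$ be the event that $y$ lies in the hull of a present block of size in $(K/2,K]$. Then, for large $N$,*
$$\int_{\mathcal W}\mathbb P(\mathcal G_y)\,dy\le N^{2/3}(1+\mathcal D).$$

*Proof.* Use $g^2\le2(g^D)^2+2(g-g^D)^2$ and $\widetilde W=1$. The terms (6.4) integrate to $O(1)$.

For (6.5), put $\Upsilon_{\max}=Ce^{\beta m/100}\le CN^{0.08}$. Successive conditioning on sublattices of spacing $CK$, followed by Jensen's inequality, gives
$$\mathbb E_0\exp\Big(\frac1{CK^3\Upsilon_{\max}}\int_{\mathcal W}\Upsilon_y\,dy\Big)\le C.$$
Hence $\int_{\mathcal W}\Upsilon\le CK^4N^2\Upsilon_{\max}$ off an event of $\nu\otimes\nu$-probability $Ce^{-KN^2}$. That event can be ignored, since $g^2\le e^{CN^2}$. On its complement the Newton potential of $\Upsilon\mathbb 1_{\mathcal W}$ is at most $C\Upsilon_{\max}(K^4N^2)^{2/3}$. By (6.2), the total contribution is at most $CK^7N^{1/3+0.08}\mathcal D$. ∎

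## 7. The Gibbs–Thomson Law

**Proposition 7.1.** *Let $f_t^N=(g^N_t)^2\le e^{CN^2}$, $t\in[0,t_0]$, be probability densities with $\int_0^{t_0}\mathcal D\,dt\le C$. Suppose that, for each $t$, the function $\sigma^N(N\cdot)$ converges in $L^1_{\rm loc}$, in probability, to a deterministic $\chi_t$. Along a subsequence, let*
$$w_N(t,x):=2N\,\nu(g\,\bar u_{Nx})\rightharpoonup w\ \text{ in }L^2(\dot H^1),\qquad N^{-2}\mathcal H(f^N_t)\rightharpoonup\mathfrak h(t).$$
*Then there are varifolds $V_t$ such that, for a.e. $t$, (3.3) holds and*
$$\tau\operatorname{Per}\chi_t+c_0\tau(|V_t|-\operatorname{Per}\chi_t)\le\mathfrak h(t).$$

Such subsequences exist, since $\|\nabla w_N\|_2^2\le C\mathcal D$ by (6.1). We suppress $t$ in the proof. Errors are understood after integration in $t$. Thus $\sqrt{\mathcal D/N}$ and $\mathcal D/N$, for example, tend to zero.

### 7.1. The surface stress

Fix $\varepsilon$ and $\varphi$ as in Proposition 5.4, with $\int\varphi\ge1-\varepsilon$. Put $c_\ell=(\ell^3\int\varphi)^{-1}$, and define
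$$E_x=\{m(\Lambda_x)>K\},\qquad E'_x=\{m(\Lambda_x)>\log^{7/4}N\}.$$

**Lemma 7.2.** *For large $\ell$ and then large $N$, with constants independent of $\varepsilon$, $\varphi$, $\ell$ and the ball defining $\mathcal W$,*
$$\ell^{-3}\int_{\mathcal W}\mathbb E\big[1+|\Sigma\cap\Lambda_x|;E_x\big]\,dx\le CN^2,\tag{7.1}$$
$$\ell^{-3}\int_{\mathcal W}\mathbb E\big[(1-\varepsilon)\tau\hat\alpha_x\mathbb 1_{E'_x}+c\,\hat\alpha_x\mathbb 1_{E_x\setminus E'_x}\big]\,dx\le\mathcal H(f)+C\ell^{-1/2}N^2.\tag{7.2}$$
*The bound (7.1) also holds with $K/2$ in place of $K$.*

*Proof.* It suffices to bound the sums over a tiling by cubes $Q_{\ell/2}(x)$, uniformly in its position. Consider the clusters of diameter at least $\sqrt\ell$ that meet a tile with $x\in\mathcal W$ on which $E_x$ holds. The tiles met by these clusters form connected *groups*.

Shorter clusters contribute at most $C\ell^3$ to $m(\Lambda_x)$. So the clusters of each group have total size $m\ge3K/8$, even for the threshold $K/2$. The group has $j\le Cm/\sqrt\ell$ tiles. For large $\ell$, there are at most $C_0^m$ choices of a group through a given tile together with its void cells.

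Assign to each group the number $\beta m/4$. By (2.2) and the expansion of a product, the $\mathbb E_0$-exponential moment of the sum is at most
$$\exp\Big(CN^3\sum_{m\ge3K/8}e^{-\beta m/2}\Big)=e^{O(N^{3/2})}.$$
The entropy inequality gives $\mathbb E\sum m\le CN^2$, and hence (7.1).

For (7.2), call a group large if $j\ge\log^{3/2}N$. Every tile on which $E'_x$ holds is in a large group. Specify large groups by their tiles only, and assign to them $(1-\varepsilon)\tau\sum\alpha_x-C_1j$. Keep $\beta m/4$ for the other groups. Distinct groups occupy disjoint tiles, so (5.2) and (2.2) can be applied successively. For a large absolute $C_1$, the exponential moment is again $e^{O(N^{3/2})}$. Apply the entropy inequality and the bound $\mathbb E\sum j\le C\ell^{-1/2}N^2$. ∎

Define a matrix-valued measure by
$$\int h\,d\mathsf M'_N=-\frac{c_\ell}{N^2}\int h(x/N)\,\mathbb E\big[\nu_{\Lambda_x}(S_x);E'_x\big]\,dx.$$
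Define $\mathsf M''_N$ in the same way with $E_x\setminus E'_x$. By (6.3) and (7.1), the conditional expectation $\nu_{\Lambda_x}$ may be inserted or removed in all integrals of this kind. By (5.3) and (7.1), the measures are bounded. Let $\mathsf M',\mathsf M''$ be subsequential limits as $N\to\infty$ and then $\ell\to\infty$. We shall prove that, for every smooth compactly supported $B(t,x)$,
$$\int\nabla B:d(\mathsf M'+\mathsf M'')=\rho\int\chi\operatorname{div}(wB).\tag{7.3}$$

This implies Proposition 7.1. Indeed, $\nabla\sigma^N$ vanishes in $\Lambda_x$ unless $E'_x$ holds. Apply (5.3) with $\sigma'=\sigma^N$, and take a further limit $\varepsilon\to0$. The pairs $(\mathsf M',-\tau\nabla\chi)$ and $(\mathsf M'',0)$ become $\mathcal K$-valued measures.

A measurable selection gives varifolds $V',V''$ with
$$\mathsf M'=\tau\int(I-n\otimes n)\,dV',\qquad \mathsf M''=\tau\int(I-n\otimes n)\,dV'',$$
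whose mean normals are $-\nabla\chi$ and 0. By (5.3) and (7.2), we have $\tau|V'|+c_0\tau|V''|\le\mathfrak h$ for some $c_0\in(0,1]$. Since $|V'|\ge\operatorname{Per}\chi$, the varifold $V=V'+V''$ has the required properties.

### 7.2. The random cutoff

Choose $\mathcal W$ to contain the support of $B(\cdot/N)$, with a margin of order $N$. Let $E^-_x$ be defined like $E_x$, with $3\ell$ and $K/2$ in place of $\ell$ and $K$. Put
$$\mu(dx)=\ell^{-1}\mathbb 1_{E^-_x}\mathbb 1_{\mathcal W}(x)\,dx.$$
We claim that, with $C$ independent of $\ell$,
$$\limsup_{N\to\infty}N^{-2}\,\mathbb E\,\mu(X)\le C.\tag{7.4}$$
On $E^-_x$, a cluster crosses $Q_{3\ell}(x)\setminus Q_{2\ell}(x)$. Resample the box of side $9\ell$, and apply Sect. 5 at that scale. If a long contour meets $Q_{4\ell}(x)$, the long contours have volume at least $c\ell^2$ in the box, off a negligible event. If none does, the configuration there belongs to a pure system, and the crossing is negligible by (2.2). Now use (6.3) and (7.1), at the scale $9\ell$ and the threshold $K/2$. This proves (7.4).

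Let $\psi_0=N^{-1}\mu*|\cdot|^{-1}$. Define $\psi$ in the same way, with the kernel smoothly cut off to vanish for $|x|\le\log^2N$ and left unchanged for $|x|\ge2\log^2N$. Then $|\psi-\psi_0|\le CN^{-1}\log^4N$. The event $E^-_x$ depends only on cells within distance $O(K)$ of $x$. Hence $\psi$ near a point does not depend on $Y$ within distance $O(K)$ of that point.

Fix $M\ge1$ and a smooth decreasing $\zeta$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Set
$$\omega_x=\mathbb 1_{E_x^c}\,\zeta(\psi(x)/M),\qquad b(y)=c_\ell\int(1-\omega_x)\,\varphi_x(y)\,NB(x/N)\,dx.$$
Let $B_N$ be the same integral with $\omega=0$. Then $b=B_N$ near every cluster of size greater than $K$. Split
$$\nabla b=W^1+W,\qquad W^1_y=c_\ell\int\mathbb 1_{E_x}\,\varphi_x(y)\,\nabla B(x/N)\,dx.$$
The weight $\omega_x$ does not depend on the content of $\Lambda_x$. So $W_y$ and $W^1_y$ do not depend on $Y$ within distance $c\ell$ of $y$. Also, $W_y=0$ unless $E_x$ fails for some $x$ with $y\in\operatorname{supp}\varphi_x$.

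On $\mathcal W$, define
$$\widetilde W_y=1+\ell^{-3}\int_{Q_\ell(y)}N|\nabla\psi|\,\mathbb 1_{\{\psi\le2M\}}+\frac N\ell\,\mathbb 1_{E^-_y}\,\mathbb 1_{\{\psi(y)\le3M\}},$$
and put $\widetilde W=0$ elsewhere.

**Lemma 7.3.** *For large $N$, with $C$ depending on $M,\varphi,B$ but not on $\ell$, the following hold.*

*(i) $\widetilde W\le CN$, $\ \widetilde W*|\cdot|^{-1}\le CN^2$, and $\int\widetilde W\le CN^3$.*

*(ii) $|W|+\ell|\nabla W|\le C\widetilde W_y$ on $Q_{\ell^{2/3}}(y)$.*

*(iii) $\widetilde W_y$ is increasing in the cells within distance $O(K)$ of $y$. If $D$ is a present block of size at most $K/2$ whose hull contains $y$, then $|W_y(Y)|\le C\widetilde W_y(Y\setminus D)$.*

*Proof.* If $\psi\le3M$ somewhere near $\mathcal W$, then $\mu(X)\le CN^2$. As $\mu$ has density at most 1, it follows that $|\nabla\psi|\le CN^{-1/3}$. In the opposite case only the constant term of $\widetilde W$ is present.

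The last term of $\widetilde W$ is at most $N\mu$. Its potential is at most $N^2(3M+1)$ on its support, and so at most twice that everywhere. For the middle term, use
$$\int_{\{\psi_0\le3M\}}|\nabla\psi_0|^2=\int\nabla\psi_0\cdot\nabla\min(\psi_0,3M)\le12\pi M\mu(X)/N\le CN.$$
Young's inequality gives $N\|\nabla(\psi-\psi_0)\|_2\le CN\log^2N$. The middle term therefore has $L^2$ norm at most $CN^{3/2}$, and its potential is at most $CN^2$. This proves (i).

For (ii), suppose first that $E_x$ fails throughout $Q_{2\ell/3}(y)$. Then move one derivative from $\varphi_x$ to the smooth function $(1-\omega_x)B(x/N)$. Otherwise $E_y^-$ holds. If $\psi(y)\le3M$, use the trivial bound $CN/\ell$. If $\psi(y)>3M$, then $\omega=0$ nearby.

Removing $D$ lowers $m(\Lambda_x)$ by at most $K/2$ and leaves $\psi$ unchanged near $y$. The same argument thus gives (iii). ∎

By (6.2) and Lemma 7.3(i),
$$\mathbb E_0\int\widetilde W(u^2+\bar u^2)\le CN\mathcal D.\tag{7.5}$$
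The same holds with $u$ translated.

### 7.3. Proving (7.3)

*Step 1: the total force is small.* For a compactly supported Lipschitz field $j$, writing $G=(G-k*G)+k*G$ gives
$$\Big|\int G\operatorname{div}j\Big|\le C\iint a(y-y')\,|G(y)-G(y')|\,\big(|j(y)|+|\operatorname{div}j(y)|\big)\,dy\,dy'.$$
Since $\omega_x$ does not depend on the content of $\Lambda_x$, we may apply (2.6) and (2.1) to the random field $k*b$. Take $G(y)=g(\gamma\cup y)^2$ and $j=r\,(k*b)$. The Cauchy–Schwarz inequality gives
$$N^{-2}\Big|\mathbb E\int\nabla b:(T_y-pI)\,dy\Big|\le C\sqrt{\mathcal D}\,\Big(N^{-3}\,\mathbb E\int_{\mathcal W}(1-\omega_x)\,dx\Big)^{1/2}+\frac{C\mathcal D}N.$$
The average of $\psi$ over $\mathcal W$ is at most $CN^{-2}\mu(X)$. By (7.1), (7.4) and Markov's inequality, the limit superior of the right side is at most $CM^{-1/2}$. Here $C$ is independent of $\ell$ and $M$.

The part $W^1$ of $\nabla b$ contributes $-\int\nabla B:d(\mathsf M'+\mathsf M'')$ in the limit. It therefore suffices to prove that, for fixed $M$,
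$$N^{-2}\,\mathbb E\int W_y:(T_y-pI)\,dy\to\rho\int\chi\operatorname{div}(wB)\tag{7.6}$$
as $N\to\infty$ and then $\ell\to\infty$.

*Step 2: reduction to null functions.* A prime denotes evaluation at $\eta'$. Write
$$T_y-pI=(T_y-F_y)+(F_y-F'_y)+(F'_y-pI).$$
Consider the last term. By (2.7), (2.6) and (2.1), its integral against $\nabla b$ has mean zero. Against $W^1$, its mean is $O(e^{-c\ell}\ell^3N^2)$, by Lemma 2.1(ii) and (7.1). So it does not contribute to (7.6).

Let $D_y=D(\Lambda)$ for a cube $\Lambda$ of fixed size on which $F_y$ depends, and let $m_y$ be its size. If $W_y\ne0$, then $m_y\le K$. Sizes above $K/2$ contribute $O(N^{-1/3}(1+\mathcal D))$, by Corollary 6.3 and the bound $|W|\le CN$.

The swap in $D_y$ preserves $W_y$ and the law of the erased configuration. It changes the sign of $F_y-F'_y$. On $\{m_y=m\}$ we may therefore replace the density $g^2$ by $g^2-(g^{D_y})^2$. Apply Lemma 6.2, Lemma 7.3(iii) and (7.5). For $m\le K/2$, the contribution of size $m$ to (7.6) is at most
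$$Ce^{-\beta m/3}\sqrt{\mathcal D}+Cm^3e^{\beta m/100}\,\mathcal D/N.$$
The sum over $m_0<m\le K/2$ is $O(e^{-m_0})$ in the limit, uniformly in $\ell$.

For the remaining sizes, put
$$G^m_y(\eta)=\int(F_y-F'_y)\,\mathbb 1_{\{m_y=m\}}\,\nu(d\eta'),\qquad G_y=T_y-F_y+\sum_{m\le m_0}G^m_y.$$
The swap shows that $G_y^m$ is null. It remains null if $\eta'$ is conditioned on its void cells outside $Q_{c\ell}(y)$, and then it changes by $O_{m_0}(e^{-c\ell})$. By Lemma 6.1 and (7.5), a null function of that magnitude contributes $O_{m_0}(e^{-c\ell})$. Thus we may replace $T_y-pI$ in (7.6) by $G_y$.

*Step 3: the linear response.* Integrate $\bar\gamma$ out of $G_y$, and let $\varkappa_y(y',\gamma)$ be the kernel given by Lemma 6.1. Then $\Phi_y=\int\varkappa_y(y',\cdot)\,dy'$ is a bounded local function.

By (7.5), the terms $u_{y'}^2$ contribute $O(\mathcal D/N)$. By (6.1) and $\int\widetilde W^2\le CN^4$, replacing $u_{y'}$ by $\bar u_y$ costs $O(\sqrt{\mathcal D/N})$. We are left with
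$$2N^{-2}\,\mathbb E_0\Big[g\int W_y:\Phi_y\;\bar u_y\,dy\Big].\tag{7.7}$$

We claim that $\nu_i(\Phi_y)\to\rho_iI$ as $m_0\to\infty$, uniformly in $y$. Lemma 6.1, applied to the particle number in place of $f$, gives $\nu_i(\Phi_y)=\nu_i(G_y\,\gamma(Q))$ for all large cubes $Q$. The functions $G_y^m$ are null, have range $O(m)$, and are exponentially small in $L^2(\nu_i)$. Their sum is $F_y-pI$. Hence $\nu_i(\Phi_y)$ converges to the matrix $\mathsf c_i$ characterized by
$$\nu_i\Big((T_y-pI)\sum_{x\in\gamma}h(x/R)\Big)=h(y/R)\,\mathsf c_i+O(1/R)$$
for smooth compactly supported $h$. On the other hand, (2.6) and (2.1) give
$$\nu_i\Big(\int\nabla b_0:dT\ \sum_{x\in\gamma}h(x)\Big)=\rho_i\int h\operatorname{div}b_0$$
for deterministic $b_0$. Taking $b_0$ and $h$ slowly varying shows that $\mathsf c_i=\rho_iI$.

By Lemma 7.3(ii) and (6.1), we may average $\Phi_y-\nu_{\sigma(y)}(\Phi_y)$ in (7.7) over the scale $\ell^{2/3}$. The limiting error is $O_{m_0}(\ell^{-1/3})$. By (7.5), the averaged term contributes at most
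$$C\sqrt{\mathcal D}\,\Big(N^{-3}\,\mathbb E\int\widetilde W_y\,\Xi_y^2\,dy\Big)^{1/2}.$$
This vanishes as $N\to\infty$ and then $\ell\to\infty$. For the first two terms of $\widetilde W$, use their $L^2$ bounds and Corollary 5.3. For the third, use (6.3), Lemma 5.2 and (7.4). Thus $\Phi_y$ may be replaced by $\rho_{\sigma(y)}I$, with an error that tends to zero with $1/m_0$.

*Step 4: integration by parts.* Let $\sigma^*$ be the phase function of the long contours that lie in clusters of size greater than $K$. It differs from $\sigma$ only in hulls of clusters with size in $[c\sqrt\ell,K]$. Lemma 6.2, (7.5) and Corollary 6.3 give
$$\mathbb E\int_{\mathcal W}(1+|W_y|)\,\mathbb 1_{\{\sigma\ne\sigma^*\}}\,dy\le Ce^{-c\sqrt\ell}N^3+N^2(1+\mathcal D).$$
So we may replace $\sigma$ by $\sigma^*$. We may also replace $\operatorname{tr}W$ by $\operatorname{div}b$, because $W^1$ is bounded and its support has mean volume $O_\ell(N^2)$.

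The field $B_N-b$ vanishes near the support of $\nabla\sigma^*$. Therefore
$$\int\rho_{\sigma^*}\,\bar u\operatorname{div}b=\int\rho_{\sigma^*}\operatorname{div}(\bar uB_N)-\int\rho_{\sigma^*}\,b\cdot\nabla\bar u.$$
The last term contributes $O(M^{-1/2})$, exactly as in Step 1. In the first term on the right, Corollary 5.3 allows us to replace $\sigma^*$ by $\chi(\cdot/N)$. Its contribution then converges to
$$\int(\rho_0+\rho\chi)\operatorname{div}(wB)=\rho\int\chi\operatorname{div}(wB).$$
This proves (7.6) up to an error $O(M^{-1/2})$, which is enough. Neither side of (7.3) depends on $m_0$ or $M$, so we let $m_0\to\infty$ and then $M\to\infty$. The proof of Proposition 7.1 is complete. ∎

## 8. Uniqueness

We use the following standard result; see [7] and [23, Chapter 26]. Suppose that sets $G_j$ satisfy $\operatorname{Per}G_j\le\operatorname{Per}G'+\lambda|G'\triangle G_j|$ for all $G'$, and converge in $L^1$ to a bounded smooth set. Then their boundaries are eventually normal graphs over the limiting boundary, with $C^1$ norms tending to zero.

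**Lemma 8.1.** *Let $\Omega_t$ be a classical solution on $[0,t_0]$. Every varifold solution with datum $(\mathbb 1_{\Omega_0},\tau\operatorname{Per}\Omega_0)$ equals $\chi^*_t:=\mathbb 1_{\Omega_t}$ on $[0,t_0]$.*

*Proof.* Rescale $t$ and $w$ so that $\rho=\kappa=\tau=1$. Let $w^*$ be the classical potential. Let $d$ be the signed distance to $\partial\Omega_t$, negative inside, and let $\pi$ be the projection on $\partial\Omega_t$. We use three smooth compactly supported auxiliary fields.

- $\xi=\zeta(d)\nabla d$, where now $\zeta$ has small support, $\zeta(0)=1$ and $0\le\zeta\le1-c\min(d^2,1)$.
- $B$ equals $v(\pi x)\nabla d$ near $\operatorname{supp}\xi$. There $\partial_td+B\cdot\nabla d=0$.
- $\vartheta$ equals $d$ near $\partial\Omega_t$ and has the strict sign of $d$ in a large closed ball containing all $\Omega_t$ and $\operatorname{supp}B$. Outside that ball it is nonnegative and independent of $t$.

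Put $\mathsf U=\operatorname{div}\xi-\vartheta$, so that $\mathsf U=w^*$ on $\partial\Omega_t$. Define
$$\mathfrak E(t)=\operatorname{Per}\Omega_0-\int_0^t\|\nabla w\|_2^2-\int\chi\operatorname{div}\xi+\int(\chi-\chi^*)\vartheta.$$
This function is absolutely continuous, and $\mathfrak E(0)=0$. By (3.4),
$$\mathfrak E\ge c_0\int(1-n\cdot\xi)\,dV+\int|\chi-\chi^*|\,|\vartheta|.\tag{8.1}$$
If $\mathfrak E$ is small, then so is $\|\chi-\chi^*\|_1$. Outside the large ball this follows by isoperimetry. By Grönwall's inequality, it suffices to show that $\mathfrak E'\le C\mathfrak E$ for a.e. $t$ at which $\mathfrak E$ is small.

Since $\int\nabla\mathsf U\cdot\nabla w^*=\|\nabla w^*\|_2^2=-\frac d{dt}\operatorname{Per}\Omega_t$, equation (3.2) gives
$$\mathfrak E'=-\|\nabla w\|_2^2+\int\nabla\mathsf U\cdot\nabla w-\int(\chi-\chi^*)\,\partial_t\mathsf U.\tag{8.2}$$
This is negative if $\|\nabla w\|_2$ is large. We may thus assume $\|\nabla w\|_2\le C$.

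*Step 1: two properties of $S=\operatorname{supp}|\nabla\chi_t|$.* For a.e. $t$, the function $w_t$ is harmonic off $S$. Indeed, let $h$ be supported in a fixed ball. At the times when $S$ misses the ball, $\int h\chi_t$ takes only two values. Its derivative vanishes a.e. on that set of times.

Next, test (3.3) with $(x-x_0)\zeta_1(|x-x_0|/R)$, where $\zeta_1$ is a decreasing cutoff equal to 1 near the origin. The right side is $O(R^{5/2})$ by the Sobolev inequality. This gives
$$\frac d{dR}\Big(R^{-2}\int\zeta_1(|x-x_0|/R)\,dV\Big)\ge-CR^{-1/2}.$$
Starting at reduced boundary points and passing to their closure, we obtain
$$V(B_R(x_0)\times\mathbb S^2)\ge cR^2,\qquad x_0\in S,\quad R\le1.\tag{8.3}$$

*Step 2: a reduction.* Suppose $\mathsf Y\in L^2$ satisfies $\operatorname{div}\mathsf Y=-B\cdot\nabla\chi$. Suppose $h\in\dot H^1$ is Lipschitz and equals $\mathsf U$ on $S$. Write $\delta V(B)=\int(I-n\otimes n):\nabla B\,dV$. Harmonicity, (3.3) and integration by parts give, respectively,
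$$\int\nabla\mathsf U\cdot\nabla w=\int\nabla h\cdot\nabla w,\qquad \delta V(B)=-\int\mathsf Y\cdot\nabla w,\qquad\int\nabla h\cdot\mathsf Y=-\int\chi\operatorname{div}(\mathsf UB).$$
Completing the square in (8.2) yields
$$\mathfrak E'\le\tfrac14\|\nabla h-\mathsf Y\|_2^2+\Big[\delta V(B)-\int\chi\operatorname{div}(\mathsf UB)-\int(\chi-\chi^*)\,\partial_t\mathsf U\Big].$$
We have $\int n\cdot\operatorname{curl}(B\times\xi)\,dV=0$, $(\xi\cdot\nabla)B=0$, and $\partial_t\xi+(B\cdot\nabla)\xi=-(\nabla B)^{\mathsf T}\xi$. By these identities the bracket equals
$$\int\Big((1-n\cdot\xi)\operatorname{div}B-(n-\xi)\cdot\big((n-\xi)\cdot\nabla\big)B\Big)\,dV+\int(\chi-\chi^*)\big(\partial_t\vartheta+\operatorname{div}(\vartheta B)\big).$$
The last factor is $O(|\vartheta|)$. So the bracket is at most $C\mathfrak E$ by (8.1). It remains to find $h$ and $\mathsf Y$ with $\|\nabla h-\mathsf Y\|_2^2\le C\mathfrak E$.

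*Step 3: a regular approximation.* Let $G$ minimize $\operatorname{Per}G+\lambda\|\mathbb 1_G-\chi\|_1$, where $\lambda=\|\operatorname{div}\xi\|_\infty+1$. Comparison with $\chi$ gives
$$\int_{\partial G}(1-n\cdot\xi)\,dS+\|\mathbb 1_G-\chi\|_1\le\operatorname{Per}\chi-\int\chi\operatorname{div}\xi\le C\mathfrak E.$$
By the quoted result, $\partial G$ is the normal graph of a function $\mathsf g$ over $\partial\Omega_t$, with small $C^1$ norm. The last inequality gives $\|\mathsf g\|_{H^1}^2\le C\mathfrak E$.

Put $d_G=\min(\operatorname{dist}(\cdot,\partial G),1)$. The Lipschitz field $(1-d_G)\xi$ agrees with $\xi$ on $\partial G$. Hence
$$\int d_G\,dV\le|V|-\int\chi\operatorname{div}\big((1-d_G)\xi\big)\le|V|-\int\chi\operatorname{div}\xi+C\|\mathbb 1_G-\chi\|_1\le C\mathfrak E.\tag{8.4}$$

*Step 4: the choice of $\mathsf Y$ and $h$.* By the jump condition, $\mathsf Z=\nabla w^*+B\chi^*$ is Lipschitz, and $\operatorname{div}\mathsf Z=\chi^*\operatorname{div}B$. Set
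$$\mathsf Y=\mathsf Z-B\chi+\nabla\Delta^{-1}\big((\chi-\chi^*)\operatorname{div}B\big).$$
By the trace and Sobolev inequalities, the last term has $L^2$ norm at most $C\|\mathsf g\|_2+C\|\mathbb 1_G-\chi\|_1^{5/6}$. Thus $\|\mathsf Y-(\mathsf Z-B\mathbb 1_G)\|_2^2\le C\mathfrak E$.

Let $\Psi(x)=x-\zeta_2(d)\,\mathsf g(\pi x)\nabla d$, where $\zeta_2$ is a cutoff of small support equal to 1 near zero. This diffeomorphism maps $G$ onto $\Omega_t$. The function $q=(w^*-\mathsf U)\circ\Psi$ is Lipschitz, and $|q|\le C_1d_G$. By the chain rule,
$$\|\nabla(\mathsf U+q)-(\mathsf Z-B\mathbb 1_G)\|_2^2\le C\|\mathsf g\|_{H^1}^2\le C\mathfrak E.$$
Let $\tilde q$ be $q$ truncated at $\pm10C_1\operatorname{dist}(\cdot,S)$, and put $h=\mathsf U+\tilde q$.

The set $\{\tilde q\ne q\}$ is covered by the balls $B_{d_G(y)/9}(y)$ with $y\in S$. By (8.3), the integral of $d_G\,dV$ over such a ball is at least $c\,d_G(y)^3$. Vitali's covering lemma and (8.4) give $|\{\tilde q\ne q\}|\le C\mathfrak E$. Both gradients are bounded, so $\|\nabla h-\mathsf Y\|_2^2\le C\mathfrak E$. ∎

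## 9. Completing the Proof

Let $\mathbf P$ be the law of the stationary process accelerated by $N^3$. Let $\mathbf P_N$ be the law of the accelerated process started from $f_0^N\nu$.

### 9.1. Proving item (i)

Let $\mathbf Q\le e^{CN^2}\mathbf P$ be a path law, with marginals $f_t\nu$. We use the Donsker–Varadhan formula for symmetric processes [9]:
$$\mathcal E(\sqrt f)=\sup_\phi\nu(-f\,L\phi/\phi).$$
The supremum is over bounded $\phi\ge c>0$ in the domain of the generator with $L\phi$ bounded. Apply the entropy inequality to the exponential martingales of $\log\phi$, for the process and for its time reversal, with $\phi$ piecewise constant in time. Adding the two inequalities cancels the boundary terms. Taking the supremum gives
$$\int_0^{t_0}\mathcal D\,dt=N\int_0^{t_0}\mathcal E(\sqrt{f_t})\,dt\le C.\tag{9.1}$$

By (2.1), for every test function $h$,
$$\nu\Big(f\sum_{x\in\gamma}\frac{h(x)}{r(x,\gamma\setminus x)}\Big)=\int h(x)\,\big(1+\nu(2gu_x+u_x^2)\big)\,dx.\tag{9.2}$$
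By Taylor's formula, (6.1) and (6.2), the mean drift of $\langle\varrho_t^N,h\rangle$ is therefore $\kappa\int w_N\Delta h+o(1)$, after integration in time. Under $\mathbf P_N$ the martingale part has $L^2$ norm $O(1/N)$. Poisson domination and the bound on $f$ give uniform integrability of $\langle\varrho^N_t,h\rangle$.

Let $\mathbf Q$ be $\mathbf P_N$ conditioned on an event of probability at least $c/N$. The preceding facts yield
$$\mathbf Q\big(\langle\varrho^N_t-\varrho^N_s,h\rangle\big)=\kappa\int_s^t\!\!\int w_N\Delta h+o(1)=O(\sqrt{t-s})+o(1).\tag{9.3}$$

Take a subsequence along which the variables $\langle\varrho^N_t,h\rangle$ converge jointly in law, for rational $t$ and a countable dense set of $h$. Fix a point of the support of the limit. Condition $\mathbf P_N$ on neighbourhoods of this point that shrink so slowly that their probabilities remain at least $1/N$. Call the conditioned laws $\mathbf Q_N$.

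By (9.3), the chosen point extends to a weakly continuous path. Conditioning further in (9.3) shows that, under $\mathbf Q_N$, convergence to this path holds in probability at every time. The same argument under $\mathbf P_N$ extends the convergence in law to all finite sets of times.

By Corollary 5.3 and compactness in $BV$, the path is $\rho_0+\rho\chi_t$, where $\chi_t$ is an indicator of finite perimeter. Moreover, $\sigma^N(N\cdot)\to\chi_t$ in probability. Now (9.1) and Proposition 7.1 give $w$, $V$ and (3.3), while (9.3) gives (3.2). Since $\chi_t-\chi_0\in\dot H^{-1}$, it is $\chi_t$, and not $1-\chi_t$, that has finite volume.

It remains to prove (3.4). For smooth compactly supported $h(s,x)$, put $\mathsf X_s=N^{-1}\sum_xh(s,x/N)$, the sum being over the configuration at accelerated time $s$. By reversibility,
$$\mathsf R=\exp\Big(\mathsf X_0-\mathsf X_t+\int_0^t\big(\partial_s\mathsf X_s-N^3e^{-\mathsf X_s}Le^{\mathsf X_s}\big)\,ds\Big)$$
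has $\mathbf P$-mean at most one, given the configuration at time $t$. The entropy inequality gives
$$\mathcal H(f_t)+\mathbf Q_N(\log\mathsf R)\le N^2(\mathfrak F+o(1)).$$
By (9.2) and (3.2),
$$N^{-2}\,\mathbf Q_N(\log\mathsf R)\to\kappa\int_0^t\!\!\int\big(2\nabla h\cdot\nabla w-|\nabla h|^2\big).$$
Taking the supremum over a countable dense set of $h$, we get $\mathfrak h(t)+\kappa\int_0^t\|\nabla w\|_2^2\le\mathfrak F$ for a.e. $t$. Together with Proposition 7.1, this is (3.4). A diagonal choice covers all $t_0$. Thus every point of the support is a varifold solution. ∎

### 9.2. Proving items (ii) and (iii)

By Lemma 4.3 and Corollary 5.3, the laws $\nu(\cdot\mid\mathcal A_N)$ satisfy (3.1) with $\mathfrak F=\tau\operatorname{Per}\Omega_0$. For any such initial laws, item (i) and Lemma 8.1 show that all limits coincide with the classical solution. This proves (ii).

For a ball of radius $R$ centred at the origin,
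$$w=\frac{2\tau}{\rho\max(R,|x|)},\qquad R'=-\frac{2\kappa\tau}{\rho^2R^2}.$$
This gives (iii) before the extinction time $t_*=\rho^2R_0^3/(6\kappa\tau)$. By (3.2), the potential of any limit agrees with the classical one on $[0,t_*)$. Hence
$$\kappa\int_0^{t_*}\|\nabla w\|_2^2\,dt=4\pi R_0^2\,\tau=\mathfrak F.$$
Now (3.4) and weak continuity force $\chi_t=0$ for all $t\ge t_*$. This completes the proof of Theorem 3.3. ∎

## References

1. N. D. Alikakos, P. W. Bates, X. Chen, Convergence of the Cahn–Hilliard equation to the Hele-Shaw model, *Arch. Ration. Mech. Anal.* 128 (1994).
2. T. Bodineau, D. Ioffe, Y. Velenik, Rigorous probabilistic analysis of equilibrium crystal shapes, *J. Math. Phys.* 41 (2000).
3. L. Caffarelli, A. Córdoba, Uniform convergence of a singular perturbation problem, *Comm. Pure Appl. Math.* 48 (1995).
4. R. Cerf, Á. Pisztora, On the Wulff crystal in the Ising model, *Ann. Probab.* 28 (2000).
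5. J. T. Chayes, L. Chayes, R. Kotecký, The analysis of the Widom–Rowlinson model by stochastic geometric methods, *Comm. Math. Phys.* 172 (1995).
6. X. Chen, Global asymptotic limit of solutions of the Cahn–Hilliard equation, *J. Differential Geom.* 44 (1996).
7. M. Cicalese, G. P. Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, *Arch. Ration. Mech. Anal.* 206 (2012).
8. A. De Masi, E. Orlandi, E. Presutti, L. Triolo, Glauber evolution with Kac potentials I, *Nonlinearity* 7 (1994).
9. J.-D. Deuschel, D. W. Stroock, *Large Deviations*, Academic Press, 1989, Sect. 4.2.
10. J. Fischer, S. Hensel, T. Laux, T. M. Simon, A weak-strong uniqueness principle for the Mullins–Sekerka equation, arXiv:2404.02682.
11. T. Funaki, H. Spohn, Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model, *Comm. Math. Phys.* 185 (1997).
12. T. Funaki, K. Tsunoda, Motion by mean curvature from Glauber–Kawasaki dynamics, *J. Stat. Phys.* 177 (2019).
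13. G. Giacomin, J. L. Lebowitz, Phase segregation dynamics in particle systems with long range interactions II: Interface motion, *SIAM J. Appl. Math.* 58 (1998).
14. M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, *Comm. Math. Phys.* 118 (1988).
15. J. H. Irving, J. G. Kirkwood, The statistical mechanical theory of transport processes IV, *J. Chem. Phys.* 18 (1950).
16. M. Jerrum, A. Sinclair, Approximating the permanent, *SIAM J. Comput.* 18 (1989).
17. M. A. Katsoulakis, P. E. Souganidis, Generalized motion by mean curvature as a macroscopic limit of stochastic Ising models with long range interactions and Glauber dynamics, *Comm. Math. Phys.* 169 (1995).
18. J. G. Kirkwood, F. P. Buff, The statistical mechanical theory of surface tension, *J. Chem. Phys.* 17 (1949).
19. Yu. Kondratiev, E. Lytvynov, M. Röckner, Equilibrium Kawasaki dynamics of continuous particle systems, *Infin. Dimens. Anal. Quantum Probab. Relat. Top.* 10 (2007).
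20. Yu. Kozitsky, M. Röckner, A Markov process for a continuum infinite particle system with attraction, arXiv preprint (2022).
21. H. Lacoin, F. Simenhaus, F. L. Toninelli, Zero-temperature 2D Ising model and anisotropic curve-shortening flow, arXiv:1112.3160.
22. I. M. Lifshitz, V. V. Slyozov, The kinetics of precipitation from supersaturated solid solutions, *J. Phys. Chem. Solids* 19 (1961).
23. F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.
24. W. W. Mullins, R. F. Sekerka, Morphological stability of a particle growing by diffusion or heat flow, *J. Appl. Phys.* 34 (1963).
25. D. Ruelle, Existence of a phase transition in a continuous classical system, *Phys. Rev. Lett.* 27 (1971).
26. R. Schätzle, Hypersurfaces with mean curvature given by an ambient Sobolev function, *J. Differential Geom.* 58 (2001).
27. H. Spohn, Interface motion in models with stochastic dynamics, *J. Stat. Phys.* 71 (1993).
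28. J. van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, *Comm. Math. Phys.* 152 (1993).
29. B. Widom, J. S. Rowlinson, New model for the study of liquid–vapor phase transitions, *J. Chem. Phys.* 52 (1970).
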